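\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in,footskip=0.25in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}

\newcommand\Z{{\mathbb{Z}}}
\newcommand\N{{\mathbb{N}}}
\newcommand{\Val}{\mathrm{val}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\un}[1]{\langle #1\rangle}
\newcommand{\dg}{\trianglerighteq}
\newcommand{\one}{\mathbf{1}}

\title{On cyclic groups and matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many disjoint $n\times n$ matrix products can be packed into the addition table of $\Z_N$? We show that for every $\varepsilon>0$ and all large $N$, one can pack $N/n^{9/4+\varepsilon}$ of them, with $n$ polynomially large in $N$. Thus simultaneous triple product property constructions in cyclic groups prove $\omega\le 9/4$. This brings the group--theoretic approach of Cohn, Kleinberg, Szegedy, and Umans level with OpenAI's recent bound, and gives a short combinatorial proof of that bound.

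The same construction works for sums of $d$ elements, with exponent $d^2/4$. For every even $d$ this is best possible among all abelian groups. We also disprove the weakest of the conjectures that Pratt proposed as barriers for cyclic groups, by showing that $\Val(\Z_N)\ge N^{6/5}$ for large $N$. Skew corner-free sets, which were introduced in search of such barriers, turn out to perform one of the steps of the construction.
\end{abstract}

\section{Introduction}

Let $\omega$ be the infimum of those $\tau$ for which two $n\times n$ matrices can be multiplied with $O(n^\tau)$ arithmetic operations. After more than three decades of bounds close to $2.37$, OpenAI \cite{OAI} recently proved that $\omega\le 9/4$. See \cite{ABZ,Li} for expositions and \cite{Pass} for a constructive version.\footnote{A smaller value is claimed in \cite{Sun}. We have not checked this claim, and later work such as \cite{Li,Zhou} takes $9/4$ as the benchmark. Nothing below depends on it.}

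The earlier bounds have a combinatorial description, given by the group--theoretic approach of \cite{CU,CKSU}. The \emph{addition hypergraph} $X_G$ of a finite abelian group $G$ has three copies of $G$ as its parts, and the triples with sum zero as its edges. The \emph{matrix multiplication hypergraph} $M_n$ has three copies of $[n]^2$ as its parts, and the triples $((x,y),(y,z),(z,x))$ as its edges. We say that $G$ \emph{packs} $k$ copies of $M_n$ if their disjoint union is an induced subhypergraph of $X_G$. Such packings are the same thing as \emph{simultaneous triple product property} (STPP) constructions \cite[Proposition 2.6]{Pratt}, and by \cite[Theorem 5.5]{CKSU} each of them gives
\begin{equation}\label{eqn:stpp}
k\,n^{\omega}\le |G|.
\end{equation}

Groups of bounded exponent cannot prove $\omega=2$ through \eqref{eqn:stpp} \cite{BCCGNSU}. Pratt \cite{Pratt} asked what can be done with cyclic groups, and proposed a chain of conjectures, any of which would show that they fail too. The strongest said that a subset of $[n]^2$ with no \emph{skew corner}
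\[(x,y),\ (x,y+\delta),\ (x+\delta,y'),\qquad \delta\ne0,\]
has size at most $n^{1+o(1)}$. Pohoata and Zakharov \cite{PZ} disproved this, and Beker \cite{Beker} found such sets of size $n^{2-o(1)}$. Their examples do not address the weakest conjecture in the chain, which says that a quantity $\Val(\Z_N)$, recalled in Section~\ref{sec:val}, is at most $N^{1+o(1)}$.

The bound $9/4$ raises a further question. Its proof starts from polynomial multiplication, whose support is an induced subhypergraph of $X_{\Z_N}$. But one of its main steps is a change of basis coming from the representation theory of $\mathrm{SL}_2$ (ingredient (D3) of \cite{ABZ}), whereas a packing may only delete variables. Is the new bound within reach of the group--theoretic approach at all?

\subsection{Packings in cyclic groups}

Our main result is that it is.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a $c>0$ such that for all sufficiently large $N$, the group $\Z_N$ packs $k$ copies of $M_n$, where
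\[ n\ge N^c\qquad\text{and}\qquad k\,n^{9/4+\varepsilon}\ge N.\]
In particular, STPP constructions in cyclic groups prove that $\omega\le 9/4$.
\end{theorem}

The best exponent that we have seen recorded for STPP constructions, in any family of groups, is the value $2.37\ldots$ given by the laser method. We also obtain $9/4$ in the groups $\Z_q^\ell$ with $q\to\infty$, and more generally in abelian groups with $o(\log|G|)$ cyclic factors (Corollary~\ref{cor:groups}).

Theorem~\ref{thm:main} is the case $d=3$ of a statement about sums of $d$ elements. Let $K_d(n)$ be the $d$-partite hypergraph with one edge for each labelling $(x_{ij})$ of the pairs $\{i,j\}\subseteq\{1,\dots,d\}$ by elements of $[n]$. The vertex of this edge in part $i$ is $(x_{ij})_{j\ne i}$. This is the support of the complete graph tensor of \cite{CVZ}, and $K_3(n)=M_n$. Packings are defined as before, with $X_G$ now consisting of the $d$-tuples with sum zero.

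\begin{theorem}\label{thm:clique}
Fix $d\ge3$. For every $\varepsilon>0$ there is a $c>0$ such that for all sufficiently large $N$, the group $\Z_N$ packs $k$ copies of $K_d(n)$, where
\[ n\ge N^c\qquad\text{and}\qquad k\,n^{d^2/4+\varepsilon}\ge N.\]
\end{theorem}

Every packing of this kind in an abelian group $G$ satisfies $k\,n^{\lfloor d^2/4\rfloor}\le|G|$ (Proposition~\ref{prop:pack}). So for every even $d$, the analogue of Pratt's question has a positive answer: cyclic groups attain the exponent given by the packing bound. That the complete graph \emph{tensor} has exponent at most $d^2/4$ was shown independently by Khoruzhii and by Zhou (see \cite{Zhou}). What is new in Theorem~\ref{thm:clique} is that deleting variables from one convolution suffices.

Finally, we settle Pratt's weakest conjecture.

\begin{theorem}\label{thm:val}
For all sufficiently large $N$, $\Val(\Z_N)\ge N^{6/5}$. Hence \cite[Conjecture 4.1]{Pratt} is false.
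\end{theorem}

We do not improve the upper bound on $\omega$ itself, and we do not decide whether cyclic groups can give $\omega=2$. Theorem~\ref{thm:main} shows that no barrier for them can lie above $9/4$.

\subsection{Paper overview}

In Section~\ref{sec:bg} we recall combinatorial degenerations, in which unwanted edges are removed by giving them positive weight, and we show that in cyclic groups these can be turned into packings. In Section~\ref{sec:sep} we show how to pull apart hypergraphs that are vertex-disjoint in only two of their parts. This is the separation lemma of \cite{OAI,OAI2}, in the combinatorial form given in \cite{Li} for $d=3$. We note that it is also what a large skew corner-free set does.

The main new step is Proposition~\ref{prop:cut} in Section~\ref{sec:zn}, which takes the place of the change of basis in \cite{OAI}. We take $q$ parallel copies of a convolution of intervals and cut each of them into $q$ shorter convolutions, placing the cuts differently in different copies. This produces $q$ disjoint hypergraphs, in each of which all of the spare length has been gathered into one copy. There it is just enough to apply the tripling construction of \cite{OAI}. Iterating this step proves Theorem~\ref{thm:clique}, with no use of the asymptotic spectrum of tensors.

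In Section~\ref{sec:val} we prove Theorem~\ref{thm:val}, and we determine the exponents of the relaxations of $\Val(\Z_N)$ that are defined in \cite{Pratt} by forbidding corners.

\section{Background}\label{sec:bg}

Fix $d\ge3$, and write $[n]=\{0,\dots,n-1\}$ and $\N=\{1,2,\dots\}$. A \emph{hypergraph} consists of finite parts $V_1,\dots,V_d$ and a nonempty set of edges in $V_1\times\dots\times V_d$. Isolated vertices are always discarded, and isomorphisms respect the order of the parts. The product $H\otimes H'$ has parts $V_i\times V_i'$ and one edge for each pair consisting of an edge of $H$ and an edge of $H'$. We write $H^r$ for the $r$-fold product. We will use three families of hypergraphs.
\begin{itemize}
\item The matching $\un{k}$ has $k$ disjoint edges. Thus $\un{k}\otimes H$ is the disjoint union of $k$ copies of $H$.
\item For $i\ne j$, parts $i$ and $j$ of $E_{ij}(n)$ are copies of $[n]$ and the other parts are single vertices. A tuple is an edge when its entries in parts $i$ and $j$ agree. Thus $K_d(n)=\bigotimes_{i<j}E_{ij}(n)$.
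\item For $\ell\in\N^d$, the edges of the convolution $P_j(\ell)$ are the $x\in\Z^d$ with $\sum_m x_m=0$ and $x_m\in[\ell_m]$ for all $m\ne j$. This hypergraph does not depend on $\ell_j$. For $a\in\N^{d-1}$ we write $P(a)=P_d(a_1,\dots,a_{d-1},1)$.
\end{itemize}
Note that $\un{k}\otimes\un{k'}=\un{kk'}$ and $E_{ij}(n)\otimes E_{ij}(n')=E_{ij}(nn')$. For a vector $\ell$ of positive integers, $|\ell|$ is the sum of its entries, and $e_i$ is the $i$th standard basis vector.

We first record the packing bound.

\begin{proposition}\label{prop:pack}
If an abelian group $G$ packs $k$ copies of $K_d(n)$, then $k\,n^{\lfloor d^2/4\rfloor}\le|G|$.
\end{proposition}
\begin{proof}
Let $h=\lfloor d/2\rfloor$. In each copy, consider the edges in which $x_{ij}=0$ whenever $i,j\le h$ or $i,j>h$. There are $k\,n^{h(d-h)}$ of these in total. Suppose that the first $h$ vertices of two such edges have the same sum in $G$. Then the first $h$ vertices of one and the last $d-h$ vertices of the other sum to zero, so they form an edge of the packing. Hence the two edges lie in the same copy and have the same labelling.
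\end{proof}

It is convenient to work in $\Z$ and to reduce modulo $N$ only at the end.

\begin{definition}
A hypergraph \emph{fits in} $N\in\N$ if there are injections $\varphi_i:V_i\to\Z$ such that for every $v\in V_1\times\dots\times V_d$, the sum $\sum_i\varphi_i(v_i)$ has absolute value less than $N$, and is zero if and only if $v$ is an edge.
\end{definition}

\begin{proposition}\label{prop:fit}
\begin{enumerate}
\item If $H$ fits in $N$, then it is an induced subhypergraph of $X_{\Z_{N'}}$ for every $N'\ge N$.
\item If $H$ fits in $N$ and $H'$ fits in $N'$, then $H\otimes H'$ fits in $NN'$.
\item $P_j(\ell)$ fits in $\sum_{m\ne j}\ell_m$, $E_{ij}(n)$ fits in $n$, and $\un{k}$ fits in $d^k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Replacing one vertex of an edge by another shows that any two values of $\varphi_i$ differ by less than $N$. So $\varphi_i$ remains injective modulo $N'$, and (1) follows. For (2), use the maps $\varphi_i+N\varphi_i'$, which are injective for the same reason. If $|s|<N$ and $|s'|<N'$, then $|s+Ns'|<NN'$, and $s+Ns'=0$ only when $s=s'=0$.

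For (3), use the identity maps for $P_j(\ell)$. For $E_{ij}(n)$ use $x$ on part $i$, $-x$ on part $j$, and $0$ elsewhere. For $\un{k}$, send $u\in[k]$ to $d^u$ in the first $d-1$ parts and to $-(d-1)d^u$ in the last, and use uniqueness of expansions in base $d$.
\end{proof}

\subsection{From degenerations to packings}

The following notion goes back to Strassen \cite{Strassen}.

\begin{definition}
Give each vertex of $H$ an integer weight, and let the weight of an edge be the sum of the weights of its vertices. We write $H\dg H'$ if this can be done so that every edge has nonnegative weight and the edges of weight zero form a copy of $H'$.
\end{definition}

Deleting vertices is a special case: give them weight $1$ and all others weight $0$. The relation $\dg$ is preserved by products, by adding weights. It is also transitive: if $w$ witnesses $H\dg H'$ and $w'$ (extended by zero) witnesses $H'\dg H''$, then $Cw+w'$ witnesses $H\dg H''$ for large $C$.

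Weights can be removed by taking powers and applying the pigeonhole principle, as is done for matchings in \cite{BCCGNSU}. We need a version that keeps whole copies of $K_d(n)$.

\begin{proposition}\label{prop:remove}
Suppose that $F$ fits in $N_0\ge2$ and that $F\dg\un{k_0}\otimes K_d(n_0)$. Let $N\ge N_0$ and $s=\lfloor\log_{N_0}N\rfloor$. Then $\Z_N$ packs $k$ copies of $K_d(n)$ with
\[k\ge\Omega(k_0^s/s^d),\qquad n\ge\Omega(n_0^s/s),\]
where the implied constants do not depend on $N$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:fit}, $F^s$ is an induced subhypergraph of $X_{\Z_N}$. We have $F^s\dg\un{k_0^s}\otimes K_d(n_0^s)$, with vertex weights of absolute value at most $W=O(s)$.

Fix one of the copies of $K_d(n_0^s)$, and let $w_i$ be the weight function on its $i$th part. For every labelling $(x_{ij})$,
\begin{equation}\label{eqn:zero}
\sum_i w_i\big((x_{ij})_{j\ne i}\big)=0.
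\end{equation}
If $i,j,j'$ are distinct, then $w_i$ is the only term of \eqref{eqn:zero} that involves both $x_{ij}$ and $x_{ij'}$. Taking a difference in each of these two variables shows that all mixed second differences of $w_i$ vanish. Therefore
\[w_i\big((x_{ij})_{j\ne i}\big)=w_i(0)+\sum_{j\ne i}w_{ij}(x_{ij})\]
for integer functions $w_{ij}$ with $w_{ij}(0)=0$ and $|w_{ij}|\le2W$. By \eqref{eqn:zero}, $w_{ji}=-w_{ij}$. For each pair $\{i,j\}$, restrict $x_{ij}$ to a set of $n=\lceil n_0^s/(4W+1)\rceil$ values on which $w_{ij}$ is constant. What remains is a copy of $K_d(n)$ whose $i$th part has constant weight $c_i$, where $\sum_ic_i=0$.

Do this in every copy. At least $k_0^s/(2W+1)^d$ of the smaller copies have the same vector $(c_1,\dots,c_d)$. Every edge of $F^s$ spanned by their vertices has weight zero, and so is an edge of one of them. Hence their union is induced.
\end{proof}

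\section{Separation and skew corners}\label{sec:sep}

Only the ratio $|G|/k$ matters in \eqref{eqn:stpp}. We may therefore enlarge the group at no cost, as long as the number of copies grows by about the same factor. The next definition keeps track of such steps.

\begin{definition}\label{def:cat}
We write $H\gtrsim H'$ if for every $\eta>0$ there are $r,k,N\in\N$ with $N\le2^{\eta r}k$, and a hypergraph $F$ fitting in $N$, such that
\[F\otimes H^r\dg\un{k}\otimes(H')^r.\]
\end{definition}

By taking powers, we may replace $r$ here by any multiple of $r$. The relation $\gtrsim$ has the familiar properties of asymptotic restriction of tensors.

\begin{proposition}\label{prop:rules}
\begin{enumerate}
\item If $H\dg H'$, then $H\gtrsim H'$. If $H$ fits in $N$, then $\un{N}\gtrsim H$.
\item The relation $\gtrsim$ is transitive. It is preserved by products, and by applying the same permutation of the parts to both sides.
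\item If $H^t\gtrsim(H')^t$ for some $t\in\N$, then $H\gtrsim H'$.
\item If $A$ fits in some $N_0$ and $A\otimes H\gtrsim A\otimes H'$, then $H\gtrsim H'$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), take $r=1$, with $F=\un{1}$ and $k=1$ in the first case, and $F=H$ and $k=N$ in the second. For transitivity and products, choose witnesses with parameter $\eta/2$ and a common $r$, and multiply the two hypergraphs $F$ and the two integers $k$. The claim about permutations is immediate from the definition, as is (3).

For (4), induction gives $A\otimes H^t\gtrsim A\otimes(H')^t$ for every $t$. Keeping one edge of $A$, we get $A\otimes H^t\gtrsim(H')^t$. Take a witness $r,k,N,F$ for this with $\eta=1$. Then
\[(F\otimes A^r)\otimes H^{tr}\dg\un{k}\otimes(H')^{tr},\]
and $F\otimes A^r$ fits in $(2N_0)^rk$. For any given $\eta>0$, this is at most $2^{\eta tr}k$ once $t$ is large.
\end{proof}

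\begin{definition}
Let $i\ne j$. We say that $H$ is an \emph{$(i,j)$-sum} of $H_0,\dots,H_{M-1}$ if the vertices in parts $i$ and $j$ can be given labels in $[M]$ so that the two labelled vertices of each edge have the same label, and the edges with label $u$ form a copy of $H_u$.
\end{definition}

The summands may overlap arbitrarily in the other $d-2$ parts. The separation lemma of \cite{OAI,OAI2} removes these overlaps. The proof below follows \cite{Li}.

\begin{proposition}\label{prop:sep}
If $H$ is an $(i,j)$-sum of $H_0,\dots,H_{M-1}$, then
\[P_j(M,\dots,M)\otimes H\ \dg\ E_{ij}(M)\otimes(H_0\sqcup\dots\sqcup H_{M-1}).\]
\end{proposition}
\begin{proof}
An edge on the left consists of an edge $x$ of $P_j(M,\dots,M)$ and an edge of $H$, with label $u$ say. Give it weight
\[\sum_{m\ne i,j}(x_m-u)^2=\sum_{m\ne i,j}x_m^2+\big(2ux_i+(d-2)u^2\big)+2ux_j.\]
This is a sum of vertex weights, since the vertices in parts $i$ and $j$ each determine $u$. It vanishes exactly when $x_m=u$ for all $m\ne i,j$. Every vertex of an edge of weight zero therefore determines $u$, so edges of weight zero with different labels are disjoint. For fixed $u$, the coordinate $x_i\in[M]$ is free and $x_j=-x_i-(d-2)u$. These edges form $E_{ij}(M)\otimes H_u$.
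\end{proof}

\begin{remark}\label{rem:skew}
For $d=3$, a skew corner-free set $S\subseteq[M]^2$ does the same job without weights. Let $Y_u=\{y:(u,y)\in S\}$, and index the summands by $U=\{u:Y_u\ne\emptyset\}$. In the equation $x+y=z$, allow $x\in U$ in the unlabelled part, and allow $y\in Y_u$ and $z\in u+Y_u$ at vertices with label $u$. A solution has $x=u+(y'-y)$ with $y,y'\in Y_u$. Since column $x$ of $S$ is nonempty, this is a skew corner unless $x=u$. So the summands are separated, and the $u$th is multiplied by $E_{ij}(|Y_u|)$. Beker's sets \cite{Beker} have $M^{1-o(1)}$ columns of size $M^{1-o(1)}$, and so they match Proposition~\ref{prop:sep} up to factors of $M^{o(1)}$.
\end{remark}

\begin{corollary}\label{cor:sep}
If $H$ is an $(i,j)$-sum of $H_0,\dots,H_{M-1}$, then
\[H^M\gtrsim E_{ij}(M)^M\otimes H_0\otimes\dots\otimes H_{M-1}.\]
\end{corollary}
\begin{proof}
Let $H'=H_0\otimes\dots\otimes H_{M-1}$. The hypergraph $H^{Mr}$ is an $(i,j)$-sum whose labels are the words in $[M]^{Mr}$. Delete all labelled vertices except those whose word uses each letter $r$ times. The number $L$ of such words is at least $M^{Mr}/p$, where $p=(Mr+1)^M$, and each of the corresponding summands is isomorphic to $(H')^r$. By Proposition~\ref{prop:sep},
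\[E_{ij}(p)\otimes P_j(L,\dots,L)\otimes H^{Mr}\ \dg\ \un{L}\otimes E_{ij}(pL)\otimes(H')^r\ \dg\ \un{L}\otimes\big(E_{ij}(M)^M\otimes H'\big)^r.\]
The product of the first two factors on the left fits in $dpL$, and $dp=2^{o(r)}$.
\end{proof}

\section{Packings in $\Z_N$ and their applications}\label{sec:zn}

We begin with the tripling construction of \cite{OAI}, stated for $d$ parts.

\begin{proposition}\label{prop:triple}
Let $i\ne j$ and $\ell\in\N^d$. Then $P_j(\ell+|\ell|e_i)\dg H$, where $H$ is an $(i,j)$-sum of $P_j(\ell)$, $P_i(\ell)$, and $P_j(\ell)$. The weights can be taken to vanish outside parts $i$ and $j$.
\end{proposition}
\begin{proof}
Write $y=x_i$, $z=-x_j$, and $b=\sum_{m\ne i,j}\ell_m$, so that $|\ell|=\ell_i+b+\ell_j$. Every edge satisfies $y\le z<y+b$. Label the vertices in parts $i$ and $j$ as follows.
\[
\begin{array}{c|ccc}
\text{label}&0&1&2\\\hline
\text{part }i&y<\ell_i&\ell_i\le y<|\ell|&|\ell|\le y<|\ell|+\ell_i\\
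\text{part }j&z<\ell_i+b&\ell_i+b\le z<|\ell|&|\ell|\le z
\end{array}
\]
On an edge, if $y$ has label $0$ or $2$, then $z$ has the same label. If $z$ has label $1$, then so does $y$. Give weight $1$ to each $y$ of label $1$, weight $-1$ to each $z$ of label $1$, and weight $0$ to everything else. Then all edges have nonnegative weight, and an edge has weight zero exactly when its two labels agree.

For label $0$ or $2$, the coordinates $x_m$ with $m\ne i,j$ are free and $x_i$ ranges freely over an interval of length $\ell_i$. This gives $P_j(\ell)$. For label $1$, the same coordinates are free and $x_j$ ranges freely over an interval of length $\ell_j$. This gives $P_i(\ell)$.
\end{proof}

So lengthening one interval by $|\ell|$ gives two more summands. We would like to lengthen it by only $|\ell|/q$, and gain $2/q$ of a summand. The key proposition of this paper says that on average this can be done.

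\begin{proposition}\label{prop:cut}
Let $i\ne j$, $\ell\in\N^d$, and $q\in\N$. Then
\[P_j(q\ell+|\ell|e_i)\otimes E_{ij}(q)\ \dg\ \un{q}\otimes H,\]
where $H$ is an $(i,j)$-sum of $q+1$ copies of $P_j(\ell)$ and one copy of $P_i(\ell)$.
\end{proposition}
\begin{proof}
An edge on the left is a pair $(x,v)$, where $x$ is an edge of the convolution and $v\in[q]$. The vertices in parts $i$ and $j$ each determine $v$. For $0\le u\le q$ define thresholds
\[t_i(u,v)=u\ell_i+|\ell|\cdot\one[u>v],\qquad t_m(u,v)=u\ell_m\quad(m\ne i,j).\]
For fixed $v$ and $m\ne j$, these cut the range of $x_m$ into the $q$ intervals
\[I_m(u,v)=\{x_m: t_m(u,v)\le x_m<t_m(u+1,v)\},\qquad u\in[q].\]
The interval $I_m(u,v)$ has length $\ell_m$, except that $I_i(v,v)$ has length $\ell_i+|\ell|$.

For $1\le u<q$ and $m\ne j$, let $\xi_{m,u}=2(x_m-t_m(u,v))+1$. This integer is never zero, and it is positive exactly when $x_m\ge t_m(u,v)$. Give the edge $(x,v)$ the weight
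\[\sum_{u=1}^{q-1}\Big(\sum_{m\ne j}|\xi_{m,u}|-\Big|\sum_{m\ne j}\xi_{m,u}\Big|\Big).\]
This is a sum of vertex weights. Indeed, $\xi_{m,u}$ is determined by the vertex in part $m$, because $t_m$ depends on $v$ only when $m=i$. The sum $\sum_{m\ne j}\xi_{m,u}$ is determined by the vertex $(x_j,v)$ in part $j$, because $\sum_{m\ne j}x_m=-x_j$.

By the triangle inequality the weight is nonnegative. It vanishes exactly when, for each $u$, the numbers $\xi_{m,u}$ all have the same sign. Equivalently, there is a single $u^*\in[q]$ with $x_m\in I_m(u^*,v)$ for all $m\ne j$. Every vertex of such an edge determines $u^*$. This is clear in the parts $m\ne j$, and in part $j$ it holds because $u^*$ is the number of $u$ for which $\sum_{m\ne j}\xi_{m,u}>0$. The edges of weight zero therefore form $q$ vertex-disjoint hypergraphs, one for each $u^*$.

Fix $u^*$, translate each interval $I_m(u^*,v)$ so that it starts at $0$, and translate $x_j$ to compensate. In the parts $m\ne i,j$ this translation does not depend on $v$. We obtain an $(i,j)$-sum, labelled by $v$, of $q-1$ copies of $P_j(\ell)$ and one copy of $P_j(\ell+|\ell|e_i)$, all of which share the parts $[\ell_m]$ for $m\ne i,j$. Up to renaming the labels, this hypergraph is the same for every $u^*$.

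Finally, apply Proposition~\ref{prop:triple} to the long summand. Its weights are supported on parts $i$ and $j$, so the other summands are unaffected.
\end{proof}

To treat $P_i(\ell)$ and $P_j(\ell)$ alike, we symmetrize. Let $\Sym H$ be the product of the $d!$ hypergraphs obtained by permuting the parts of $H$. By Proposition~\ref{prop:rules}, $\Sym$ preserves $\gtrsim$. For $a\in\N^{d-1}$ and $q\in\N$, set
\[\mathbf P(a)=\Sym P(a),\qquad \mathbf U(q)=\Sym\un{q}=\un{q}^{d!},\qquad \mathbf K(q)=\Sym E_{ij}(q)=K_d(q)^{2(d-2)!}.\]

\begin{corollary}\label{cor:step}
For $a\in\N^{d-1}$, $1\le i\le d-1$, and $q\in\N$,
\[\mathbf P\big(qa+(a_i+|a|)e_i\big)\otimes\mathbf K(q)\ \gtrsim\ \mathbf U(q)\otimes\mathbf K(q+2)\otimes\mathbf P(a).\]
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:cut} with $j=d$ and $\ell=(a_1,\dots,a_{d-1},a_i)$, and symmetrize. This shows that the left side is $\gtrsim\mathbf U(q)\otimes\Sym H$. Since $\ell_i=\ell_d$, the hypergraph $P_i(\ell)$ is obtained from $P_d(\ell)=P(a)$ by exchanging parts $i$ and $d$. So all $q+2$ summands of $H$ have symmetrization $\mathbf P(a)$, and Corollary~\ref{cor:sep} gives
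\[(\Sym H)^{q+2}\gtrsim\big(\mathbf K(q+2)\otimes\mathbf P(a)\big)^{q+2}.\]
Now use part (3) of Proposition~\ref{prop:rules}.
\end{proof}

The exponent $d^2/4$ can already be read off. Suppose that $q$ is large and the entries of $a$ are equal, and apply Corollary~\ref{cor:step} once for each $i$. Relative to the number of disjoint copies, the intervals grow by a factor of about $1+d/q$. In exchange, the factors $E_{ij}$ grow by a total of about $1+2(d-1)/q$. Each of the $\binom d2$ factors of $K_d(n)$ should therefore cost $n^{d/(2(d-1))}$. We now make this precise.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:clique}]
Fix $q,L\in\N$. Let $a^{(0)}=(L,\dots,L)\in\N^{d-1}$, and for $1\le i\le d-1$ let
\[a^{(i)}=qa^{(i-1)}+\big(a^{(i-1)}_i+|a^{(i-1)}|\big)e_i.\]
Then $a^{(i-1)}_i=q^{i-1}L$, and by induction $q^iL+|a^{(i)}|=d(q+1)^iL$. The $i$th entry of $a^{(d-1)}$ is therefore
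\[q^{d-1}L+d\,q^{d-1-i}(q+1)^{i-1}L\le BL,\qquad\text{where } B=q^{d-1}+d(q+1)^{d-2}.\]
Deleting vertices and applying Corollary~\ref{cor:step} $d-1$ times, we get
\[\mathbf P(BL,\dots,BL)\otimes\mathbf K(q)^{d-1}\gtrsim\big(\mathbf U(q)\otimes\mathbf K(q+2)\big)^{d-1}\otimes\mathbf P(L,\dots,L).\]
Combine these relations for $L=1,B,\dots,B^{t-1}$. Since $P(1,\dots,1)$ is a single edge and $P(B^t,\dots,B^t)$ fits in $dB^t$, we find that
\begin{equation}\label{eqn:chain}
\mathbf U(dB^t)\otimes\mathbf K\big(q^{(d-1)t}\big)\gtrsim\mathbf U\big(q^{(d-1)t}\big)\otimes\mathbf K\big((q+2)^{(d-1)t}\big).
\end{equation}
Set
\[R=\big\lceil d\,(B/q^{d-1})^t\big\rceil,\qquad m=\big\lfloor(1+2/q)^{(d-1)t}\big\rfloor,\qquad A=\mathbf U\big(q^{(d-1)t}\big)\otimes\mathbf K\big(q^{(d-1)t}\big).\]
By \eqref{eqn:chain}, $A\otimes\mathbf U(R)\gtrsim A\otimes\mathbf K(m)$. The hypergraph $A$ fits in some integer by Proposition~\ref{prop:fit}, so it can be cancelled. Writing $R_1=R^{d!}$ and $n_1=m^{2(d-2)!}$, we have shown that
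\begin{equation}\label{eqn:final}
\un{R_1}\gtrsim K_d(n_1).
\end{equation}
As $t\to\infty$,
\[\frac{\log R_1}{\log n_1}\longrightarrow\binom d2\cdot\frac{\log\big(1+d(q+1)^{d-2}/q^{d-1}\big)}{(d-1)\log(1+2/q)},\]
and as $q\to\infty$ the right side tends to $\binom d2\frac{d}{2(d-1)}=d^2/4$. Fix $q$ and $t$ so that $n_1\ge2$ and $R_1\le n_1^{d^2/4+\varepsilon/3}$.

It remains to turn \eqref{eqn:final} into a packing. Take a witness for it with $\eta=\varepsilon/6$, and with $r$ so large that $d\le2^{\eta r}$. Writing $n_0=n_1^r$, we have
\[F\otimes\un{R_1^r}\dg\un{k_0}\otimes K_d(n_0),\]
where $F$ fits in some $N_1\le2^{\eta r}k_0$. For every $L$ we also have $P(L,\dots,L)\dg\un{L}$. Indeed, by Cauchy--Schwarz the weight $(d-1)\sum_{i<d}x_i^2-x_d^2$ is nonnegative on edges, and vanishes exactly when $x_1=\dots=x_{d-1}$. Hence $F'=F\otimes P(R_1^r,\dots,R_1^r)$ satisfies $F'\dg\un{k_0}\otimes K_d(n_0)$, and it fits in
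\[N_0=N_1\,d\,R_1^r\le2^{2\eta r}k_0R_1^r\le k_0\,n_0^{d^2/4+2\varepsilon/3}.\]
Apply Proposition~\ref{prop:remove} to $F'$. For large $N$ and $s=\lfloor\log_{N_0}N\rfloor$, it gives a packing in $\Z_N$ with
\[k\,n^{d^2/4+\varepsilon}\ge\frac{\big(k_0\,n_0^{d^2/4+\varepsilon}\big)^s}{s^{O(1)}}\ge N_0^s\cdot\frac{n_0^{\varepsilon s/3}}{s^{O(1)}}\ge N_0^{s+1}>N.\]
Moreover $n\ge N^c$ for any fixed $c<\log_{N_0}n_0$ and all large $N$. This proves Theorem~\ref{thm:clique}. Taking $d=3$ and using \eqref{eqn:stpp} gives Theorem~\ref{thm:main}.
\end{proof}

\subsection{Other groups and other shapes}

The exponent $9/4$ is available in every abelian group whose cyclic factors are large on average.

\begin{corollary}\label{cor:groups}
For every $\varepsilon>0$ there is a $\delta>0$ such that the following holds. If $G$ is a nontrivial product of at most $\delta\log|G|$ finite cyclic groups, then $G$ packs $k$ copies of $M_n$, where $n\ge2$ and $k\,n^{9/4+\varepsilon}>|G|$.
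\end{corollary}
\begin{proof}
Let $c$ be given by Theorem~\ref{thm:main} for $\varepsilon/2$, and let $\gamma=c\varepsilon/2$. For all large $N$, the group $\Z_N$ has a packing with $k\,n^{9/4+\varepsilon}\ge N^{1+\gamma}$. Taking $k=n=1$ for the remaining $N$, we get a constant $C>1$ such that every $\Z_N$ has a packing with $k\,n^{9/4+\varepsilon}\ge N^{1+\gamma}/C$. Packings multiply, since $X_{G\times G'}=X_G\otimes X_{G'}$. So a product $G$ of $h$ cyclic groups has a packing with $k\,n^{9/4+\varepsilon}\ge|G|^{1+\gamma}/C^h$. This exceeds $|G|$ if $\delta<\gamma/\log C$, and then $n\ge2$ because $k\le|G|$.
\end{proof}

By merging parts we also get STPP constructions for rectangular matrices. Let $M_{x,y,z}$ be the tripartite hypergraph $E_{12}(x)\otimes E_{23}(y)\otimes E_{13}(z)$.

\begin{corollary}\label{cor:rect}
Fix $a,b,c\in\N$ and $\varepsilon>0$. For all sufficiently large $N$, the group $\Z_N$ packs $k$ copies of $M_{n^{ab},n^{bc},n^{ca}}$, where $n\ge N^{\Omega(1)}$ and $k\,n^{(a+b+c)^2/4+\varepsilon}\ge N$.
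\end{corollary}
\begin{proof}
Take the packing of Theorem~\ref{thm:clique} with $d=a+b+c$, and split the parts into three classes of sizes $a,b,c$. Set $x_{ij}=0$ whenever $i$ and $j$ lie in the same class. A choice of one of the $k$ copies, together with labels for all pairs that leave a given class, specifies a vertex in each part of that class. Send this choice to the sum of these vertices in $\Z_N$. Three choices, one for each class, have images summing to zero exactly when their $d$ vertices form an edge of the packing, that is, when the copies agree and the labels are consistent. In particular each of the three maps is injective, since any choice for one class can be completed to an edge whose other two choices determine it. This is the required packing.
\end{proof}

These exponents agree with the bounds on rectangular matrix multiplication in \cite{ABZ}, which are credited there to Uzna\'nski. For $(a,b,c)=(1,1,2)$ we get $N/n^{4+\varepsilon}$ copies of $M_{n,n^2,n^2}$. This hypergraph has a part of size $n^4$, so the exponent $4$ is best possible.

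\section{$\Val(\Z_N)$ and its relaxations}\label{sec:val}

In this section $d=3$. Following \cite[Definition 3.2]{Pratt}, call $A,B,C\subseteq G$ \emph{equilateral trapezoid-free} if for all $a'\in A$ and $b'\in B$, the system $a'+b+c=a+b'+c=0$ has at most one solution $(a,b,c)\in A\times B\times C$, and the same holds with the roles of the three sets permuted. Then $\Val(G)$ is the largest number of solutions to $a+b+c=0$ that such a triple can have. Disjoint unions of copies of $M_n$ have this property, so if $G$ packs $k$ copies of $M_n$, then $\Val(G)\ge kn^3$ \cite[Proposition 3.3]{Pratt}.

Pratt conjectured that $\Val(\Z_N)\le O(N^{1+\varepsilon})$ for every $\varepsilon>0$. This is already contradicted by Theorem~\ref{thm:main}. To get the exponent $6/5$ we use a shorter construction, in which $n$ is larger relative to $N$. It applies the separation lemma to a tensor of Strassen \cite{Strassen}, as in the introductory examples of \cite{ABZ,Li}.

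\begin{proof}[Proof of Theorem~\ref{thm:val}]
Let $F$ be the hypergraph of solutions to $x+y+z=5^{2r}-1$ in nonnegative integers. It fits in $2\cdot25^r$. Let $\sigma$ denote the digit sum in base $5$. On an edge of $F$, the weight $\sigma(x)+\sigma(y)+\sigma(z)-8r$ is nonnegative, and it vanishes exactly when the addition has no carries. Hence $F\dg T^{2r}$, where $T$ is the hypergraph of solutions to $x+y+z=4$ in nonnegative integers.

In $T$, delete the vertex $x=4$ and then use the weight $\one[y\ne0]+\one[z\ne0]-1$. The surviving edges are $(x,0,4-x)$ and $(x,4-x,0)$ for $x\in[4]$. They form a $(2,3)$-sum $S$ of $E_{13}(4)$ and $E_{12}(4)$.

Let $L=\binom{2r}{r}$, so that $4^r/(2r+1)\le L\le4^r$. In $S^{2r}$, keep the $L$ labels that use both summands $r$ times. Each of the corresponding summands is a copy of $E_{13}(4^r)\otimes E_{12}(4^r)$. By Proposition~\ref{prop:sep},
\[P(L,L)\otimes F\ \dg\ \un{L}\otimes E_{23}(L)\otimes E_{13}(4^r)\otimes E_{12}(4^r)\ \dg\ \un{L}\otimes M_L.\]
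The left side fits in $N_0=4\cdot100^r$. Since $256>100^{6/5}$, we can fix $r$ so that $L^4>N_0^{6/5}$. With $s=\lfloor\log_{N_0}N\rfloor$, Proposition~\ref{prop:remove} now gives
\[\Val(\Z_N)\ge kn^3\ge\Omega(L^{4s}/s^6)\ge N^{6/5}\]
for all large $N$.
\end{proof}

The first relaxation of this problem in \cite[Definition 4.10]{Pratt} asks only that $A,B,C\subseteq\{0,\dots,n\}$ be \emph{triforce-free}. This means that for $a,a'\in A$, $b,b'\in B$, and $c,c'\in C$, the equations
\[a'+b+c=a+b'+c=a+b+c'=n\]
force $(a',b',c')=(a,b,c)$. Here the spheres of Behrend \cite{Behrend}, which also underlie Beker's construction, give the largest possible exponent.

\begin{proposition}\label{prop:triforce}
There is a triforce-free triple $A,B,C\subseteq\{0,\dots,n\}$ with at least $n^2e^{-O(\sqrt{\log n})}$ solutions to $a+b+c=n$.
\end{proposition}
\begin{proof}
Let $n$ be large, let $D=\lceil\sqrt{\log n}\rceil$, and let $m$ be the largest integer such that $t=(3m+1)^D$ is at most $n/3$. The box $\{-m,\dots,m\}^D$ contains at least $m^{2D}$ triples of vectors with sum zero. By the pigeonhole principle, there are three spheres about the origin whose intersections $A_0,B_0,C_0$ with the box contain at least
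\[m^{2D}/(Dm^2+1)^3\ge n^2e^{-O(\sqrt{\log n})}\]
of these triples. Suppose that $a'+b+c=a+b'+c=a+b+c'=0$ with $a,a'\in A_0$, $b,b'\in B_0$, and $c,c'\in C_0$. Then $a'-a=b'-b=c'-c=v$, where $v=-(a+b+c)$. Adding the three differences of squared norms gives
\[0=2\,(a+b+c)\cdot v+3\|v\|^2=\|v\|^2,\]
so $v=0$.

Let $\psi(x)=\sum_{i\in[D]}x_i(3m+1)^i$. On the box, $\psi$ is injective and $|\psi|<t$, and three vectors sum to zero if and only if their images do. So we may take $A=\psi(A_0)+t$, $B=\psi(B_0)+t$, and $C=\psi(C_0)+n-2t$.
\end{proof}

The solutions of a triforce-free triple form a subset of the triangular grid with no skew corner in any of the three directions \cite[Proposition 4.13]{Pratt}. Its projection to the first two coordinates has no skew corner in either direction. So the triangular and bi-skew problems of \cite[Definitions 4.12 and 4.17]{Pratt} also have answer $n^{2-o(1)}$, and none of these relaxations can give a power saving.

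The central problem remains open.

\begin{question}
Is there a finite abelian group $G$ that packs $k$ copies of $M_n$ with $k\,n^{9/4}>|G|$?
\end{question}

One example would give $\omega<9/4$. If there is none, then by Theorem~\ref{thm:main} the best exponent obtainable from \eqref{eqn:stpp} is exactly $9/4$.

\begin{thebibliography}{BCC{\etalchar{+}}17}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[ABZ26]{ABZ}
A.~Amanov, M.~van den Berg, and J.~Zuiddam, \emph{Multiplying matrices via polynomials: exposition and barriers}, arXiv:2610.30054, 2026.

\bibitem[Beh46]{Behrend}
F.~A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA \textbf{32} (1946), 331--332.

\bibitem[Bek24]{Beker}
A.~Beker, \emph{Improved bounds for skew corner-free sets}, arXiv:2402.19169, 2024.

\bibitem[BCC+17]{BCCGNSU}
J.~Blasiak, T.~Church, H.~Cohn, J.~A. Grochow, E.~Naslund, W.~F. Sawin, and C.~Umans, \emph{On cap sets and the group-theoretic approach to matrix multiplication}, Discrete Analysis (2017), Paper No.~3.

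\bibitem[CVZ19]{CVZ}
M.~Christandl, P.~Vrana, and J.~Zuiddam, \emph{Asymptotic tensor rank of graph tensors: beyond matrix multiplication}, Comput. Complexity \textbf{28} (2019), 57--111.

\bibitem[CKSU05]{CKSU}
H.~Cohn, R.~Kleinberg, B.~Szegedy, and C.~Umans, \emph{Group-theoretic algorithms for matrix multiplication}, FOCS 2005, 379--388.

\bibitem[CU03]{CU}
H.~Cohn and C.~Umans, \emph{A group-theoretic approach to fast matrix multiplication}, FOCS 2003, 438--449.

\bibitem[Li26]{Li}
B.~Li, \emph{Semidirect sums of tensors and the matrix multiplication exponent}, arXiv:2611.04175, 2026.

\bibitem[Ope26a]{OAI}
OpenAI, \emph{An upper bound of $9/4$ for the matrix multiplication exponent}, preprint, \texttt{github.com/openai/math}, October 2026.

\bibitem[Ope26b]{OAI2}
OpenAI, \emph{Complex matrix multiplication below $2.258$ and rectangular bounds}, preprint, \texttt{github.com/openai/math}, September 2026.

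\bibitem[Pas26]{Pass}
R.~Pass, \emph{Matrix multiplication from polynomial packings: a constructive and elementary proof of $\omega\le9/4$}, arXiv:2610.28627, 2026.

\bibitem[PZ24]{PZ}
C.~Pohoata and D.~Zakharov, \emph{On skew corner-free sets}, arXiv:2401.17507, 2024.

\bibitem[Pra24]{Pratt}
K.~Pratt, \emph{On generalized corners and matrix multiplication}, ITCS 2024. Statement numbers refer to arXiv:2309.03878.

\bibitem[Str87]{Strassen}
V.~Strassen, \emph{Relative bilinear complexity and matrix multiplication}, J. Reine Angew. Math. \textbf{375/376} (1987), 406--443.

\bibitem[Sun26]{Sun}
Z.-W. Sun, \emph{Tensor degenerations for matrix multiplication}, arXiv:2610.13971, 2026.

\bibitem[Zho26]{Zhou}
H.~Zhou, \emph{Asymptotic rank of weighted graph tensors via completely positive bounds}, arXiv:2610.34273, 2026.

\end{thebibliography}
\end{document}
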